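\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\Min}{Min}

\newcommand{\kk}{\Bbbk}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Optimality of the uniform containment of symbolic powers]{On the optimality of the uniform containment\\ of symbolic powers in ordinary powers}
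\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Ein--Lazarsfeld--Smith and Hochster--Huneke, a radical ideal $I$ of big height $h$ in a polynomial ring satisfies $I^{(hs)}\subseteq I^s$. We prove that the exponent $hs$ is optimal for every $h\ge 2$ and every $s\ge 2$. Over any field of characteristic zero, there is a homogeneous prime $P$ of height $h$ such that $P^{(hs-1)}$ is not even contained in the integral closure of $P^s$. For every even $N$, we also find a finite set of points in $\PP^N_{\CC}$ whose ideal satisfies $I^{(N+1)}\not\subseteq I^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a polynomial ring over a field $\kk$, and let $I$ be a radical ideal of \emph{big height} $h$, meaning that $h$ is the largest height of a minimal prime of $I$. Two filtrations are attached to $I$: the ordinary powers $I^s$, and the symbolic powers $I^{(s)}$, which consist of the polynomials vanishing to order at least $s$ along the zero set of $I$. For special classes of ideals both filtrations are understood in detail; see, for instance, the work of Do, Nguyen and Seyed Fakhari \cite{DNS} on fiber products. In general, the basic comparison between them is the theorem of Ein--Lazarsfeld--Smith \cite{ELS} and Hochster--Huneke \cite{HH}:
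\begin{equation}
\label{eq_ELS}
I^{(hs)}\subseteq I^s \quad \text{for all $s\ge 1$}.
\end{equation}
It is now known in all regular rings \cite{MS,Mu}. The question whether the exponent $hs$ can be lowered has driven much of the later research on symbolic powers; see the survey \cite{DDGHN}.

Bocci and Harbourne \cite{BH} used star configurations to show that the coefficient $h$ cannot be replaced by a smaller real number. Their examples leave room for the improvement
\begin{equation}
\label{eq_Harbourne}
I^{(hs-h+1)}\subseteq I^s,
\end{equation}
which Harbourne conjectured after a question of Huneke on the case $h=s=2$; see \cite{Primer,HaHu}. The containment \eqref{eq_Harbourne} holds when $s$ is a power of the characteristic \cite{Primer}, and when $R/I$ is $F$-pure \cite{GH}. Dumnicki, Szemberg and Tutaj-Gasi\'nska \cite{DST} showed that it can fail for $h=s=2$. More counterexamples in characteristic zero followed, e.g. in \cite{Cz,DS,HS,MaSz}, but all those known to us concern the same pair $(h,s)=(2,2)$. In odd characteristic, Harbourne and Seceleanu \cite{HS} used points over finite fields to violate \eqref{eq_Harbourne} for infinitely many $s$ when $h=2$, and in some cases with $h>2$. As far as we know, for every pair other than $(2,2)$, the best exponent in characteristic zero was only known to lie between $hs-h+1$ and $hs$.

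We show that it is always $hs$, even if one considers only prime ideals and enlarges $I^s$ to its integral closure $\overline{I^s}$.

\begin{thm}[= Theorem \ref{thm_prime}]
\label{thm_main}
Let $h\ge 2$ and $n\ge 2$ be integers, and let $\kk$ be an infinite perfect field.
\begin{enumerate}[\quad \rm (i)]
\item If $\chara \kk=0$ or $\chara\kk>n(h-1)$, then the standard graded polynomial ring in $n(h-1)+h+2$ variables over $\kk$ has a homogeneous prime $P$ of height $h$ such that
\[
P^{(hs-1)}\not\subseteq P^s \quad \text{for all $2\le s\le n$}.
\]
\item If $\chara\kk=0$, then some standard graded polynomial ring over $\kk$ has a homogeneous prime $P$ of height $h$ such that
\[
P^{(hs-1)}\not\subseteq \overline{P^s} \quad \text{for all $2\le s\le n$}.
\]
\end{enumerate}
\end{thm}

Thus \eqref{eq_Harbourne} fails in characteristic zero for all $h,s\ge 2$, and by the largest margin that \eqref{eq_ELS} permits. A restriction on the characteristic is unavoidable, and for $h=2$ the one in (i) is the weakest possible (Remark \ref{rem_char}).

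The proof starts from an explicit radical ideal $I=K\cap L$. Here $K$ defines a star configuration of $2^r$ hypersurfaces $\ell_S=0$, indexed by the subsets $S$ of $\{1,\ldots,r\}$, and $L$ defines a union of $r$ coordinate subspaces. The non-containment is witnessed by the polynomial
\[
F_s=\Bigl(\prod_S \ell_S\Bigr)^{s}\cdot \sum_S \frac{(-1)^{|S|}}{\ell_S}.
\]
The $\ell_S$ depend on the coordinates normal to the subspaces only through their $q$-th powers. The alternating sum vanishes on the subspaces, so it automatically vanishes there to order $q$. On the other hand, it is an $r$-fold finite difference, and this lowers the exponent of one variable in $F_s$ by $r$. Once $r$ is large, that exponent is too small for membership in $I^s$.

Note that $F_s$ does belong to $K^s\cap L^s$. We are therefore exploiting the gap between the power of an intersection and the intersection of the powers, which is also what governs the ordinary powers of fiber products in \cite[Section 5]{DNS}. The use of star configurations as nearly extremal objects comes from \cite{BH}. High multiplicity forced by $q$-th powers already occurs in the Fermat configurations of \cite{DST,HS}, and pullbacks along flat maps were applied to the containment problem in \cite{Ak}. To pass from $I$ to a prime, we deform $I$ in a way that preserves all its symbolic powers (Proposition \ref{prop_deform}).

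Harbourne's conjecture is often stated for finite sets of points in $\PP^N$, where $h=N$. The ideals above are not of this kind, and we know of no earlier counterexample in characteristic zero with $N\ge 3$. A different construction provides one in every even dimension.

\begin{thm}[= Theorem \ref{thm_points}]
For every even $N\ge 2$, there is a finite set of points in $\PP^N_{\CC}$ whose homogeneous ideal $I$ satisfies $I^{(N+1)}\not\subseteq I^2$.
\end{thm}

\noindent{\bf Organization}. Section \ref{sect_background} collects the facts we need on symbolic powers and star configurations. The radical examples are built in Section \ref{sect_radical}. They are turned into primes in Section \ref{sect_prime}, which completes the proof of Theorem \ref{thm_main}. Section \ref{sect_points} treats points, and Section \ref{sect_remarks} describes what remains open.

\section{Background}
\label{sect_background}

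Our general references are \cite{Mat} for commutative algebra and \cite{SH} for integral closure. We write $[r]=\{1,\ldots,r\}$. A radical ideal has \emph{pure height} $h$ if all its minimal primes have height $h$.

Suppose that the variables of a polynomial ring are given positive weights. For a polynomial $f$, let $v(f)$ be the least weight of a monomial of $f$. For an ideal $J$, let $v(J)=\min\{v(f)\mid f\in J\}$. Since $v$ is a valuation,
\begin{equation}
\label{eq_valuation}
v(f)\ge s\,v(J) \quad\text{for all } f\in \overline{J^s}.
\end{equation}
We also use the fact that ring homomorphisms preserve integral dependence on ideals.

\subsection{Symbolic powers}
If $I$ is a radical ideal of a noetherian ring $R$, its $m$-th symbolic power is
\[
I^{(m)}=\bigcap_{\pp\in \Min(R/I)}\left(\pp^mR_\pp\cap R\right).
\]

\begin{lem}
\label{lem_flat}
Let $R\to R'$ be a flat map of noetherian rings. Let $I$ be a radical ideal of $R$ such that $IR'$ is radical. Then $I^{(m)}R'=(IR')^{(m)}$ for all $m\ge 1$.
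\end{lem}
\begin{proof}
By \cite[Theorem 23.2]{Mat}, the associated primes of $M\otimes_R R'$ depend only on those of the finitely generated $R$-module $M$. Hence $I^{(m)}R'$ has the same associated primes as $IR'$, namely the minimal primes of $IR'$. Any such prime $\qq$ contracts to a minimal prime $\pp$ of $I$, by going down. As $I^{(m)}R_\pp=I^mR_\pp$, both ideals in the statement localize to $I^mR'_\qq$.
\end{proof}

\subsection{Star configurations}
The next lemma is a version of the well-known description of the ideal of a star configuration; compare \cite{GHMN}.

\begin{lem}
\label{lem_star}
Let $A$ be a domain containing $\kk$, and let $T=A[w_1,\ldots,w_h]$. Let $d>h$, and let $\ell_i=\lambda_i+a_i$ for $i\in[d]$, where $a_i\in A$ and $\lambda_i\in \kk[w_1,\ldots,w_h]$ is a linear form. Assume that any $h$ of the $\lambda_i$ are linearly independent, and that no $h+1$ of the $\ell_i$ have a common zero in $A^h$. Let $K$ be the ideal generated by the products of $d-h+1$ distinct $\ell_i$. Then
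\[
K=\bigcap_{J\subseteq [d],\ |J|=h}(\ell_j\mid j\in J).
\]
\end{lem}
\begin{proof}
On the line of $\kk^h$ cut out by $h-1$ of the $\lambda_i$, exactly one product of $d-h+1$ distinct $\lambda_i$ is non-zero. So these $\binom{d}{h-1}$ products are linearly independent. By a dimension count, they span the forms of degree $d-h+1$. Induction on the degree now shows that the $A$-module $T/K$ is generated by the monomials in $w_1,\ldots,w_h$ of degree at most $d-h$. There are $e=\binom dh$ of them.

For each $h$-subset $J$, the ideal $(\ell_j\mid j\in J)$ is the kernel of evaluation at a point $p_J\in A^h$, and it contains $K$. The $e$ points $p_J$ are distinct by hypothesis. Therefore the composite
\[
A^e\twoheadrightarrow T/K\longrightarrow \prod_J A=A^e
\]
is surjective over the fraction field of $A$, and hence injective. It follows that the second map is injective.
\end{proof}

\section{Non-containments for radical ideals}
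\label{sect_radical}

The following data are fixed throughout this section.

\begin{notn}
\label{notn_main}
Let $\kk$ be an infinite field, and let $h,n\ge 2$. Let $q\ge hn-1$ and $r\ge n(h-1)$ be integers such that $q$ and $r!$ are non-zero in $\kk$. Put $d=2^r$.
\begin{itemize}
\item For each $S\subseteq [r]$, choose $c_{S,1},\ldots,c_{S,h-1}\in\kk$ and consider the linear form
\[
\lambda_S=Y+\sum_{i\in S}X_i+\sum_{j=1}^{h-1}c_{S,j}Z_j.
\]
We require that
\begin{enumerate}[\quad \rm (a)]
\item any $h$ of the forms $Y+\sum_j c_{S,j}Z_j$ are linearly independent;
\item any $h+1$ of the $\lambda_S$ are linearly independent;
\item for each $j$, any $h$ of the $\lambda_S$ are linearly independent modulo $Z_j$.
\end{enumerate}
\item Let $R=\kk[x_1,\ldots,x_r,y,z_1,\ldots,z_{h-1}]$, and put
\[
\ell_S=y+\sum_{i\in S}x_i^q+\sum_{j=1}^{h-1}c_{S,j}z_j^q.
\]
\item Let $K\subseteq R$ be generated by the products of $d-h+1$ distinct $\ell_S$. Put
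\[
L=(x_1\cdots x_r,\,z_1,\ldots,z_{h-1}),\qquad I=K\cap L.
\]
\item Put
\[
G=\prod_{S\subseteq[r]}\ell_S,\qquad H=\sum_{S\subseteq [r]}(-1)^{|S|}\frac{G}{\ell_S},\qquad F_s=G^{s-1}H.
\]
\end{itemize}
\end{notn}

Conditions (a)--(c) hold for general $c_{S,j}$. This is clear for (a). For the other two, observe that two or more distinct forms $Y+\sum_{i\in S}X_i$ have a coefficient matrix of rank at least $2$. If this matrix has $h+1$ rows, appending $h-1$ general columns gives full rank. If it has $h$ rows, $h-2$ general columns suffice.

The aim of this section is the following result.

\begin{thm}
\label{thm_radical}
The ideal $I$ is radical of pure height $h$. For all $2\le s\le n$, the following hold.
\begin{enumerate}[\quad \rm (i)]
\item $F_s\in I^{(hs-1)}$ and $F_s\notin I^s$.
\item If $r>(q-1)(2h-3)$, then $F_s\notin \overline{I^s}$.
\end{enumerate}
\end{thm}

The proof rests on three lemmas. The first identifies the components of $K$.

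\begin{lem}
\label{lem_Kradical}
The ideal $K$ is radical of pure height $h$, and each of its minimal primes contains $h$ of the $\ell_S$.
\end{lem}
\begin{proof}
Let $A=\kk[x_1,\ldots,x_r]$ and $T=A[y,z_1^q,\ldots,z_{h-1}^q]\subseteq R$. Let $\mathcal J$ be a collection of $h$ subsets of $[r]$. By (a), the equations $\lambda_S=0$ with $S\in\mathcal J$ express $Y,Z_1,\ldots,Z_{h-1}$ as linear forms in the $X_i$. By (b), no other $\lambda_S$ vanishes identically under this substitution. By (c), neither does any $Z_j$.

Since $x_1^q,\ldots,x_r^q$ are algebraically independent, these statements remain true after setting $X_i=x_i^q$. So Lemma \ref{lem_star} applies to the elements $\ell_S\in T$. As $R$ is free over $T$, we obtain
\[
K=\bigcap_{\mathcal J}(\ell_S\mid S\in \mathcal J)R.
\]
Moreover, for each $\mathcal J$ there are non-zero $b_1,\ldots,b_{h-1}\in A$ such that
\[
R/(\ell_S\mid S\in \mathcal J)\cong A[z_1,\ldots,z_{h-1}]/(z_1^q-b_1,\ldots,z_{h-1}^q-b_{h-1}).
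\]
This $A$-algebra is finite and free. Because $q\neq 0$ in $\kk$, it becomes a product of separable field extensions over the fraction field of $A$. Hence it is reduced and all its components have dimension $r=\dim R-h$.
\end{proof}

\begin{lem}
\label{lem_membership}
For $1\le s\le n$, we have $F_s\in \pp^{hs-1}$ whenever $\pp$ is a minimal prime of $K$ or of $L$.
\end{lem}
\begin{proof}
Let $\pp$ be a minimal prime of $K$. Lemma \ref{lem_Kradical} gives $G\in\pp^h$ and $G/\ell_S\in \pp^{h-1}$ for every $S$. Thus $F_s\in \pp^{h(s-1)+h-1}$.

Now let $\pp=(x_i,z_1,\ldots,z_{h-1})$ be a minimal prime of $L$. Modulo $(x_i^q,z_1^q,\ldots,z_{h-1}^q)$ we have $\ell_S\equiv \ell_{S\cup\{i\}}$ for all $S\not\ni i$, and therefore $G/\ell_S\equiv G/\ell_{S\cup\{i\}}$. The terms of $H$ cancel in pairs, so
\[
H\in (x_i^q,z_1^q,\ldots,z_{h-1}^q)\subseteq \pp^q\subseteq \pp^{hs-1}. \qedhere
\]
\end{proof}

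\begin{lem}
\label{lem_monomial}
For $s\ge 1$, the monomial $u_s=y^{sd-r-1}(x_1\cdots x_r)^q$ occurs in $F_s$ with coefficient $r!$.
\end{lem}
\begin{proof}
The coefficient can be read off in the ring
\[
R[y^{-1}]/(z_1,\ldots,z_{h-1},x_1^{q+1},\ldots,x_r^{q+1}).
\]
There each $x_i^q$ has square zero, so $\ell_S$ is a unit with inverse
\[
\ell_S^{-1}=\sum_{U\subseteq S}(-1)^{|U|}\,|U|!\;y^{-|U|-1}\prod_{i\in U}x_i^q.
\]
The sum of $(-1)^{|S|}$ over all $S\supseteq U$ is zero unless $U=[r]$. Hence
\[
\sum_S(-1)^{|S|}\ell_S^{-1}=r!\,y^{-r-1}(x_1\cdots x_r)^q.
\]
The image of $F_s$ is this element multiplied by $G^s$. Every $x_i$ annihilates $(x_1\cdots x_r)^q$, so in that product $G^s$ may be replaced by $y^{sd}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_radical}]
The ideal $L$ is radical of pure height $h$. By Lemma \ref{lem_Kradical}, so are $K$ and $I$. Lemma \ref{lem_membership} then yields $F_s\in I^{(hs-1)}$.

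Let $\pi\colon R\to\kk[x_1,\ldots,x_r,y]$ be the map sending every $z_j$ to $0$, and put $b=d-h+1$. Then $\pi(I)$ is contained in the monomial ideal
\[
J=(y,x_1^q,\ldots,x_r^q)^{b}\cap (x_1\cdots x_r).
\]
A monomial $y^ax_1^{\beta_1}\cdots x_r^{\beta_r}$ belongs to $J$ if and only if
\begin{equation}
\label{eq_J}
\beta_1,\ldots,\beta_r\ge 1 \quad\text{and}\quad a+\sum_{i=1}^r\lfloor \beta_i/q\rfloor\ge b.
\end{equation}
By Lemma \ref{lem_monomial}, the monomial $u_s$ occurs in $\pi(F_s)$.

(i) Suppose that $F_s\in I^s$. Then $u_s\in J^s$, so $u_s$ is a product of $s\ge 2$ monomials of $J$. Each of them is divisible by every $x_i$, and the exponent of $x_i$ in $u_s$ is $q$. Therefore every $x_i$ has exponent less than $q$ in each factor. By \eqref{eq_J}, each factor is divisible by $y^b$. This gives
\[
sd-r-1\ge s(d-h+1),
\]
that is, $r<s(h-1)$. This contradicts $r\ge n(h-1)$.

(ii) Give $y$ the weight $q-1$ and each $x_i$ the weight $1$. For every integer $\beta\ge 1$ we have $\beta\ge (q-1)\lfloor\beta/q\rfloor+1$. So \eqref{eq_J} implies
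\[
v(J)\ge (q-1)b+r.
\]
On the other hand,
\[
v(\pi(F_s))\le v(u_s)=(q-1)(sd-1)+r.
\]
Note that $s(h-1)-1\le (s-1)(2h-3)$, the difference being $(s-2)(h-2)$. Consequently,
\begin{align*}
s\,v(J)-v(\pi(F_s))&\ge (s-1)r-(q-1)\bigl(s(h-1)-1\bigr)\\
&\ge (s-1)\bigl(r-(q-1)(2h-3)\bigr)>0.
\end{align*}
By \eqref{eq_valuation}, $\pi(F_s)\notin\overline{J^s}$, and hence $F_s\notin \overline{I^s}$.
\end{proof}

\begin{ex}
For $h=2$, conditions (b) and (c) are automatic, because no three vertices of a cube are collinear. Condition (a) says that the $c_{S,1}$ are distinct. So we may take $R=\Q[x_1,x_2,x_3,y,z]$ and
\[
\ell_S=y+\sum_{i\in S}\left(x_i^5+2^{i-1}z^5\right),\qquad S\subseteq\{1,2,3\}.
\]
The ideal $I=(G/\ell_S\mid S\subseteq[3])\cap(x_1x_2x_3,z)$ is radical of pure height $2$, and
\[
I^3\subseteq (z,\,y^{21},\,x_1^6,\,x_2^6,\,x_3^6).
\]
The element $G^2H\in I^{(5)}$ has the term $6y^{20}x_1^5x_2^5x_3^5$. Thus $I^{(5)}\not\subseteq I^3$.
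\end{ex}

\section{Non-containments for prime ideals}
\label{sect_prime}

In this section we prove the main theorem.

\begin{thm}
\label{thm_prime}
Let $h,n\ge 2$, and let $\kk$ be an infinite perfect field.
\begin{enumerate}[\quad \rm (i)]
\item If $\chara \kk=0$ or $\chara\kk>n(h-1)$, then the standard graded polynomial ring in $n(h-1)+h+2$ variables over $\kk$ has a homogeneous prime $P$ of height $h$ with $P^{(hs-1)}\not\subseteq P^s$ for all $2\le s\le n$.
\item If $\chara\kk=0$, then some standard graded polynomial ring over $\kk$ has a homogeneous prime $P$ of height $h$ with $P^{(hs-1)}\not\subseteq \overline{P^s}$ for all $2\le s\le n$.
\end{enumerate}
\end{thm}

We deduce it from Theorem \ref{thm_radical} and the following general statement. Its proof uses a principle familiar from Krasner's lemma and Tougeron's implicit function theorem \cite{To}: perturbing an equation by a sufficiently high power of its discriminant does not change the formal structure that it defines.

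\begin{prop}
\label{prop_deform}
Let $R$ be a polynomial ring over an infinite perfect field, and let $I\subseteq R$ be a radical ideal of pure height $h\ge 1$. Then there is a prime $Q\subseteq R[t]$ of height $h$ such that, for every $m\ge 1$, the substitution $t\mapsto 0$ maps $Q^{(m)}$ onto $I^{(m)}$.
\end{prop}
\begin{proof}
Put $B=R/I$. We apply separable Noether normalization and the theorem of the primitive element. After a general linear change of variables, we have $R=A[w_1,\ldots,w_h]$, where $A$ is a polynomial ring with fraction field $E$, and the following hold:
\begin{itemize}
\item $B$ is a finite torsion-free $A$-module, say of rank $e$;
\item $B\otimes_AE$ is a product of separable extensions of $E$, and it is generated as an $E$-algebra by the class $\theta$ of $w_1$.
\end{itemize}
Since $A$ is normal, the minimal polynomial $p(W)$ of $\theta$ lies in $A[W]$. Hence $C=A[\theta]$ is free with basis $1,\theta,\ldots,\theta^{e-1}$. The element $p'(\theta)$ is a unit of $C\otimes_AE=B\otimes_AE$. Clearing denominators, we find $0\neq \Delta\in A$, $c\in C$ and $g_2,\ldots,g_h\in A[W]$ such that
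\[
c\,p'(\theta)=\Delta,\qquad \Delta w_j=g_j(\theta) \quad (2\le j\le h)
\]
in $B$. In particular, $B[\Delta^{-1}]=C[\Delta^{-1}]$.

Let $Q$ be the kernel of the $A$-algebra map $R[t]\to A[\Delta^{-1}][W]$ given by
\[
w_1\mapsto W,\qquad w_j\mapsto g_j(W)/\Delta \quad (2\le j\le h),\qquad t\mapsto p(W)/\Delta^2.
\]
Then $Q$ is a prime of height $h$ that does not contain $\Delta$. After inverting $\Delta$, it is generated by
\begin{equation}
\label{eq_gensQ}
p(w_1)-t\Delta^2,\qquad \Delta w_j-g_j(w_1)\quad (2\le j\le h).
\end{equation}
Put $D=R[t]/Q$. Then $D[\Delta^{-1}]$ is free over $A[\Delta^{-1}][t]$, with basis $1,w_1,\ldots,w_1^{e-1}$.

\smallskip
\textbf{Claim}: There is an automorphism $\sigma$ of $R[[t]]$, fixing $t$ and inducing the identity modulo $t$, such that $\sigma(QR[[t]])=IR[[t]]$.

\smallskip
Assume this for the moment. The ring $B[[t]]$ is reduced, so $IR[[t]]$ and $QR[[t]]$ are radical. Lemma \ref{lem_flat}, applied to $R[t]\to R[[t]]$ and to $R\to R[[t]]$, gives
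\[
\sigma\bigl(Q^{(m)}R[[t]]\bigr)=\bigl(IR[[t]]\bigr)^{(m)}=I^{(m)}R[[t]].
\]
The proposition follows by reducing modulo $t$.

\smallskip
\emph{Proof of the Claim.} Write $p(\theta+U)=p'(\theta)U+U^2p_2(U)$ with $p_2\in C[U]$. The equation
\[
\epsilon+tc^2\epsilon^2p_2(t\Delta c\epsilon)=1
\]
has a solution $\epsilon\in C[[t]]$, whose coefficients are determined recursively. The element $\theta'=\theta+t\Delta c\epsilon$ then satisfies $p(\theta')=t\Delta^2$.

Since $\theta'\equiv\theta$ modulo $t\Delta$, for $j\ge 2$ we can write $g_j(\theta')=\Delta w_j'$, where $w_j'\in B[[t]]$ is congruent to $w_j$ modulo $t$. Put $w_1'=\theta'$. Lift each $w_j'$ to an element of $w_j+tR[[t]]$, and let $\sigma$ be the continuous $A[[t]]$-algebra endomorphism of $R[[t]]$ sending $w_j$ to this lift. It is the identity modulo $t$, hence an automorphism.

Let $\psi\colon R[[t]]\to B[[t]]$ be $\sigma$ followed by the projection. We must show that $\ker\psi=QR[[t]]$. The map $\psi$ kills the elements \eqref{eq_gensQ}, and $\Delta$ is a non-zerodivisor on $B[[t]]$. So $\psi$ kills $Q$.

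Because $\theta'\equiv \theta$ modulo $t$, the elements $1,\theta',\ldots,(\theta')^{e-1}$ form a basis of $C[[t]]$ over $A[[t]]$. Also, a power of $\Delta$ multiplies $B[[t]]$ into $C[[t]]$. Comparing bases, we see that $\psi$ induces an isomorphism
\begin{equation}
\label{eq_iso}
D[\Delta^{-1}]\otimes_{A[t]}A[[t]]\;\cong\; B[[t]][\Delta^{-1}].
\end{equation}

Next we check that $D$ is finite over $A[t]$. By \eqref{eq_iso}, multiplication by $w_j$ on $D[\Delta^{-1}]$ has the same characteristic polynomial as multiplication by $w_j'$ on $B[[t]][\Delta^{-1}]$. The element $w'_j$ is integral over the normal domain $A[[t]]$. Hence the coefficients of this polynomial lie in
\[
A[\Delta^{-1}][t]\cap A[[t]]=A[t].
\]
By the Cayley--Hamilton theorem, each $w_j\in D$ is integral over $A[t]$.

It follows that $R[[t]]/QR[[t]]$, which is the $t$-adic completion of $D$, equals $D\otimes_{A[t]}A[[t]]$. By flatness, $\Delta$ is a non-zerodivisor on this ring. So \eqref{eq_iso} shows that it maps injectively to $B[[t]]$, which proves the Claim.
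\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_prime}]
Choose $q\in\{hn-1,hn\}$ that is non-zero in $\kk$. For (i), take $r=n(h-1)$. For (ii), take $r=(q-1)(2h-3)+1$, which is at least $n(h-1)$. Let $I\subseteq R$ be as in Notation \ref{notn_main}, and let $Q\subseteq R[t]$ be the prime provided by Proposition \ref{prop_deform}.

Let $P\subseteq R[t,u]$ be the homogenization of $Q$, with all variables of degree $1$. It is a homogeneous prime of height $h$ in $r+h+2$ variables. The ring $R[t,u][u^{-1}]$ is a Laurent polynomial ring in $u$ over its degree zero part. That part is isomorphic to $R[t]$, and $P[u^{-1}]$ is extended from $Q$. By Lemma \ref{lem_flat}, the substitution $u\mapsto 1$ maps $P^{(m)}$ onto $Q^{(m)}$.

Thus the homomorphism $R[t,u]\to R$ with $t\mapsto 0$ and $u\mapsto 1$ maps $P^{(m)}$ onto $I^{(m)}$ for every $m\ge 1$. In particular, it maps $P^s$ onto $I^s$ and $\overline{P^s}$ into $\overline{I^s}$. Both assertions now follow from Theorem \ref{thm_radical}.
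\end{proof}

The uniform containment is therefore optimal in the complete and in the mixed characteristic settings as well.

\begin{cor}
Let $h,s\ge 2$. There is a prime $P$ of height $h$ with $P^{(hs-1)}\not\subseteq P^s$ in
\begin{enumerate}[\quad \rm (i)]
\item a formal power series ring over any given field of characteristic zero;
\item a regular local ring of mixed characteristic $(0,p)$, for any given prime number $p$.
\end{enumerate}
\end{cor}
\begin{proof}
Take a homogeneous prime $P\subseteq\kk[\mathbf x]$ as in Theorem \ref{thm_prime}. A non-containment of homogeneous ideals persists in $\kk[\mathbf x]_{(\mathbf x)}$ and in its completion. The completion of $\kk[\mathbf x]/P$ is a domain, since its associated graded ring is $\kk[\mathbf x]/P$. Together with Lemma \ref{lem_flat}, this gives (i). For (ii), take $\kk=\Q$ and contract $P$ to $\Z[\mathbf x]_{(p,\mathbf x)}$, of which $\Q[\mathbf x]_{(\mathbf x)}$ is a localization.
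\end{proof}

\section{Points in projective space}
\label{sect_points}

We now turn to \eqref{eq_Harbourne} for points. For $N=2$, the configuration below is of B\"or\"oczky type. Such configurations were first used in the containment problem in \cite{Cz}.

\begin{notn}
Fix an even integer $N\ge 2$ and an integer $M>16N$.
\begin{itemize}
\item Let $\mathbb T$ be the torus $\{(t_0,\ldots,t_N)\in \CC^{N+1}\mid t_0\cdots t_N=1\}$. Its coordinate ring is the group algebra $\CC[\Lambda]$ of $\Lambda=\Z^{N+1}/\Z(1,\ldots,1)$.
\item For $\lambda\in\Lambda$, put $\|\lambda\|=\max_i\lambda_i-\min_i\lambda_i$. This is an integer-valued norm.
\item Let $\varphi\colon \mathbb T\to \CC^N\subseteq \PP^N_\CC$ be given by the elementary symmetric functions $e_1,\ldots,e_N$. It maps onto $\CC^N$, so we may regard the polynomial ring $\CC[e_1,\ldots,e_N]$ as a subring of $\CC[\Lambda]$. Degrees in this subring are taken with $\deg e_i=1$.
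\item Let $\Gamma=\{t\in\mathbb T\mid t_0^{2M}=\cdots=t_N^{2M}=1\}$. Let $Z$ be the set of points $\varphi(t)$, where $t\in\Gamma$ has distinct coordinates.
\end{itemize}
\end{notn}

\begin{thm}
\label{thm_points}
The homogeneous ideal $I$ of $Z\subseteq \PP^N_\CC$ satisfies $I^{(N+1)}\not\subseteq I^2$.
\end{thm}

The proof is a parity argument, based on a description of the equations of $Z$ of low degree. Put $V=\prod_{i<j}(t_i-t_j)$, and for $\omega\in \Lambda$ put $\delta_\omega=t^{M\omega}-t^{-M\omega}$.

\begin{lem}
\label{lem_lowdegree}
Let $0\neq g\in\CC[e_1,\ldots,e_N]$ vanish on $Z$.
\begin{enumerate}[\quad \rm (i)]
\item We have $\deg g\ge M-N$.
\item If $\deg g\le M+N$, then $Vg$ is a linear combination of elements $t^\kappa\delta_\omega$ with $\|\kappa\|\le 4N$.
\end{enumerate}
\end{lem}
\begin{proof}
The exponents occurring in each $e_i$ have norm $1$, and those occurring in $V$ have norm $N$. So the exponents of $Vg$ have norm at most $\deg g+N$.

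The function $Vg$ vanishes on all of $\Gamma$, whose character group is $\Lambda/2M\Lambda$. By linear independence of characters, the coefficients of $Vg$ in each coset of $2M\Lambda$ add up to zero. Hence $Vg$ is a linear combination of binomials $t^\lambda-t^\mu$ such that
\[
\|\lambda\|,\|\mu\|\le \deg g+N \quad\text{and}\quad \lambda-\mu=2M\omega \text{ for some } 0\neq\omega\in\Lambda.
\]
For such a binomial, $M\|\omega\|\le \deg g+N$. Since $Vg\neq 0$, this proves (i).

In the situation of (ii), we get $\|\omega\|\le 1+2N/M<2$. So $\omega$ is represented by the indicator vector of a non-empty proper subset $S$ of $\{0,\ldots,N\}$. Put $\kappa=\lambda-M\omega=\mu+M\omega$, so that $t^\lambda-t^\mu=t^\kappa\delta_\omega$. For $i\in S$ and $j\notin S$, both
\[
\lambda_i-\lambda_j=M+(\kappa_i-\kappa_j)\quad\text{and}\quad \mu_j-\mu_i=M-(\kappa_i-\kappa_j)
\]
are at most $M+2N$. Therefore $|\kappa_i-\kappa_j|\le 2N$. As $S$ and its complement are non-empty, it follows that $\|\kappa\|\le 4N$.
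\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_points}]
For $\zeta\in \CC$ with $\zeta^{2M}=1$, the function $f_\zeta=\prod_i(\zeta-t_i)$ has degree $1$ in $e_1,\ldots,e_N$. At each point of $Z$, exactly $N+1$ of the $f_\zeta$ vanish. So the polynomial
\[
f=\prod_{\zeta^{2M}=1}f_\zeta=\prod_{i=0}^N\left(t_i^{2M}-1\right)
\]
has degree $2M$, and its homogenization lies in $I^{(N+1)}$.

Suppose that this homogenization lies in $I^2$. Then $f$ is a sum of products $gg'$, where $g$ and $g'$ are non-zero, vanish on $Z$, and satisfy $\deg g+\deg g'\le 2M$. By Lemma \ref{lem_lowdegree}(i), both degrees are at most $M+N$. Part (ii) of the lemma then gives
\begin{equation}
\label{eq_V2f}
V^2f=\sum_{\|\kappa\|\le 8N}t^\kappa a_\kappa,
\end{equation}
where each $a_\kappa$ is a linear combination of products $\delta_\omega\delta_{\omega'}$.

Since $M>16N$, distinct elements of $\Lambda$ of norm at most $8N$ are incongruent modulo $M\Lambda$. The corresponding monomials $t^\kappa$ are therefore linearly independent over $\CC[M\Lambda]$. This subring contains $f$ and all the $a_\kappa$, and the exponents of $V^2$ have norm at most $2N$. Choose a monomial $t^\kappa$ that occurs in $V^2$, and compare its coefficients in \eqref{eq_V2f}. We find that $f$ is a scalar multiple of $a_\kappa$.

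Finally, apply the involution $t\mapsto t^{-1}$. It changes the sign of each $\delta_\omega$, so it fixes $a_\kappa$. But it sends $f$ to $(-1)^{N+1}f=-f$, because $t_0\cdots t_N=1$ and $N$ is even. As $f\neq 0$, this is a contradiction.
\end{proof}

\section{Remarks and questions}
\label{sect_remarks}

\begin{rem}
\label{rem_char}
In characteristic $p$, the pigeonhole principle and the flatness of Frobenius give $I^{(hp-h+1)}\subseteq I^{[p]}\subseteq I^p$; see \cite{Primer}. Hence the conclusion of Theorem \ref{thm_prime}(i) is false if $p\le n$. For $h=2$, the theorem covers every other characteristic. In our construction, the dependence on the characteristic enters through the coefficient $r!$ in Lemma \ref{lem_monomial}.
\end{rem}

\begin{rem}
The stable version of Harbourne's conjecture \cite{Gr} asks that \eqref{eq_Harbourne} hold for all $s\ge s_0$, where $s_0$ may depend on $I$; see \cite{BHM} for recent work. Our primes depend on $n$, so they do not contradict this statement. They do show that, for every $h\ge 2$, the threshold $s_0$ cannot be bounded in terms of $h$.
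\end{rem}

For points, our results are much less complete than Theorem \ref{thm_main}. The sign argument in Section \ref{sect_points} needs $N$ to be even, and it only concerns $s=2$. In particular, we have not settled the following cases.

\begin{quest}
Is there a finite set of points in $\PP^2_\CC$ whose ideal satisfies $I^{(5)}\not\subseteq I^3$? Is there one in $\PP^3_\CC$ with $I^{(4)}\not\subseteq I^2$?
\end{quest}

The number of variables in Theorem \ref{thm_prime} grows with $n$, and we do not know whether this is necessary.

\begin{quest}
Fix $h\ge 2$ and a polynomial ring $R$ over $\CC$. Is there an integer $s_0$, depending only on $\dim R$, such that $I^{(hs-1)}\subseteq I^s$ for all $s\ge s_0$ and all radical ideals $I\subseteq R$ of big height $h$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{Ak} S. Akesseh, \emph{Ideal containments under flat extensions}, J. Algebra \textbf{492} (2017), 44--51.

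\bibitem{Primer} T. Bauer, S. Di Rocco, B. Harbourne, M. Kapustka, A. Knutsen, W. Syzdek and T. Szemberg, \emph{A primer on Seshadri constants}, Contemp. Math. \textbf{496} (2009), 33--70.

\bibitem{BHM} S. Bisui, T.H. H\`a and D. Mahato, \emph{Stable Harbourne conjecture and expected resurgence}, arXiv:2612.03012.

\bibitem{BH} C. Bocci and B. Harbourne, \emph{Comparing powers and symbolic powers of ideals}, J. Algebraic Geom. \textbf{19} (2010), 399--417.

\bibitem{Cz} A. Czapli\'nski, A. G{\l}\'owka, G. Malara, M. Lampa-Baczy\'nska, P. {\L}uszcz-\'Swidecka, P. Pokora and J. Szpond, \emph{A counterexample to the containment $I^{(3)}\subset I^2$ over the reals}, Adv. Geom. \textbf{16} (2016), 77--82.

\bibitem{DDGHN} H. Dao, A. De Stefani, E. Grifo, C. Huneke and L. N\'u\~nez-Betancourt, \emph{Symbolic powers of ideals}, Springer Proc. Math. Stat. \textbf{222} (2018), 387--432.

\bibitem{DNS} H.V. Do, H.D. Nguyen and S.A. Seyed Fakhari, \emph{On the ordinary and symbolic powers of fiber products}, arXiv preprint (2024).

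\bibitem{DS} B. Drabkin and A. Seceleanu, \emph{Singular loci of reflection arrangements and the containment problem}, Math. Z. \textbf{299} (2021), 867--895.

\bibitem{DST} M. Dumnicki, T. Szemberg and H. Tutaj-Gasi\'nska, \emph{Counterexamples to the $I^{(3)}\subset I^2$ containment}, J. Algebra \textbf{393} (2013), 24--29.

\bibitem{ELS} L. Ein, R. Lazarsfeld and K.E. Smith, \emph{Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. \textbf{144} (2001), 241--252.

\bibitem{GHMN} A.V. Geramita, B. Harbourne, J. Migliore and U. Nagel, \emph{Matroid configurations and symbolic powers of their ideals}, Trans. Amer. Math. Soc. \textbf{369} (2017), 7049--7066.

\bibitem{Gr} E. Grifo, \emph{A stable version of Harbourne's Conjecture and the containment problem for space monomial curves}, J. Pure Appl. Algebra \textbf{224} (2020), 106435.

\bibitem{GH} E. Grifo and C. Huneke, \emph{Symbolic powers of ideals defining F-pure and strongly F-regular rings}, Int. Math. Res. Not. IMRN (2019), 2999--3014.

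\bibitem{HaHu} B. Harbourne and C. Huneke, \emph{Are symbolic powers highly evolved?}, J. Ramanujan Math. Soc. \textbf{28A} (2013), 247--266.

\bibitem{HS} B. Harbourne and A. Seceleanu, \emph{Containment counterexamples for ideals of various configurations of points in $\PP^N$}, J. Pure Appl. Algebra \textbf{219} (2015), 1062--1072.

\bibitem{HH} M. Hochster and C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002), 349--369.

\bibitem{MS} L. Ma and K. Schwede, \emph{Perfectoid multiplier/test ideals in regular rings and bounds on symbolic powers}, Invent. Math. \textbf{214} (2018), 913--955.

\bibitem{MaSz} G. Malara and J. Szpond, \emph{Fermat-type configurations of lines in $\PP^3$ and the containment problem}, J. Pure Appl. Algebra \textbf{222} (2018), 2323--2329.

\bibitem{Mat} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge University Press, 1986.

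\bibitem{Mu} T. Murayama, \emph{Uniform bounds on symbolic powers in regular rings}, arXiv:2205.01153.

\bibitem{SH} I. Swanson and C. Huneke, \emph{Integral Closure of Ideals, Rings, and Modules}, Cambridge University Press, 2006.

\bibitem{To} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\end{thebibliography}

\end{document}
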